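\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\mfh}{\mathfrak h}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\be}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\title[Makeenko--Migdal equations for 2D Yang--Mills--Higgs]{The continuum Makeenko--Migdal equations\\ for 2D Yang--Mills--Higgs}
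\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the continuum Makeenko--Migdal equations for the $U(N)$ Yang--Mills--Higgs model in a planar box, for every Higgs representation and every stable quartic potential. They are obtained as the term-by-term limit of the lattice master loop equations. The main step is a regularity estimate for the transfer operator, uniform in the lattice spacing, which takes the place of exact solvability.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper derives the continuum loop equations of a non-Abelian gauge field coupled to a Higgs field in two dimensions. We begin with the lattice model.

Let $G=U(N)$, write $\tr=\frac1N\Tr$, and give the Lie algebra $\mfg$ the inner product $N\Tr(XY^*)$. An orthonormal basis $(L_\alpha)$ satisfies
\begin{equation}\label{magic}
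\sum_\alpha L_\alpha AL_\alpha=-\tr(A)I .
\end{equation}
The Higgs field takes values in a real Euclidean space $\mfh$ on which $G$ acts orthogonally. We fix a $G$-invariant real polynomial $P$ of degree four on $\mfh$ whose quartic part is positive away from $0$. For $\eps=1/n$ put
\begin{equation}\label{counter}
\sigma=\frac1{2\pi}\log\frac1\eps,\qquad
P_\eps(\phi)=(e^{-\sigma\Delta/2}P)(\phi)-\frac\sigma2\sum_\alpha|L_\alpha\phi|^2 .
\end{equation}
The first term is $P$ Wick ordered with variance $\sigma$. The second cancels the mass generated by the gauge field.

On $[0,1]^2\cap(\eps\Z)^2$ we place variables $Q_e\in G$ on the bonds, with $Q_{e^{-1}}=Q_e^{-1}$, and $\phi_z\in\mfh$ on the sites. For a path $\gamma$, let $Q_\gamma$ be the ordered product of its bond variables. We write $\E$ for expectation with respect to the weight
\begin{equation}\label{measure}
\prod_pS^\eps(Q_p)\;\exp\Big(-\frac12\sum_{e=(z,z')}|\phi_z-Q_e\phi_{z'}|^2-\eps^2\sum_zP_\eps(\phi_z)\Big)\dif Q\dif\phi .
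\end{equation}
Here $p$ runs over plaquettes, each bond is counted once, and $S^\eps(Q)\propto\exp(\eps^{-2}N\operatorname{Re}\Tr Q)$ is the Wilson action, normalised to be a probability density.

We set $\phi=0$ on the two vertical sides. On the bottom and top rows we use the free boundary condition of constructive field theory. Namely, the terms of the exponent lying in such a row are halved, and the row carries the Gaussian weight $\Omega$ of \eqref{vacuum}, evaluated on the Higgs field transported along the row to its left end. This amounts to continuing the square to an infinite strip in which the connection is flat and the Higgs field is free.

The observables are the \emph{Wilson loops} $W_l=\tr Q_l$ and the \emph{Higgs lines} $X_\gamma=\la\phi_z,Q_\gamma\phi_{z'}\ra$, where $\gamma$ runs from $z$ to $z'$. For a loop $l$ based at $z$ and $j=1,2$ we also need the \emph{split current}
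\begin{equation}\label{current}
I^j_{l,\delta}=\frac1\delta\sum_\alpha\tr(L_\alpha Q_l)\,\la\phi_z,L_\alpha Q_{[z,z+\delta\be_j]}\phi_{z+\delta\be_j}\ra .
\end{equation}
For $\mfh=\C^N$ this equals $(v^*Q_l\phi_z-\phi_z^*Q_lv)/(2N^2\delta)$ with $v=Q_{[z,z+\delta\be_j]}\phi_{z+\delta\be_j}$. So it is a difference of two open strings obtained by cutting $l$.

Let $e=(z,z+\eps\be_j)$ be an interior bond. Let $p_+$ and $p_-$ be the plaquettes on its left and right, traversed counterclockwise from $z$. Integrate $\tr(L_\alpha Q_l)$ by parts along $Q_e\mapsto e^{sL_\alpha}Q_e$, sum over $\alpha$ and use \eqref{magic}. The result is the \emph{lattice master loop equation}
\begin{equation}\label{lattice}
\E\frac{W_{p_+l}-W_{p_+^{-1}l}}{2\eps^2}-\E\frac{W_{p_-l}-W_{p_-^{-1}l}}{2\eps^2}
=\eps\,\E I^j_{l,\eps}-\sum\pm\,\E W_{l'}W_{l''} .
\end{equation}
The sum is over the passages of $l$ through $e^{\pm1}$, and $l=l'l''$ is the splitting at the corresponding visit to $z$. The terms on the left are the deformations.

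Loop equations go back to Makeenko and Migdal \cite{MM}; formal versions with matter fields are reviewed in \cite{Mig}. Rigorous lattice versions are in \cite{Cha,CPS}, and in \cite{SSZb} with a Higgs field. In the continuum, rigorous results concern pure Yang--Mills theory in two dimensions. There the expectation of $W_l$ depends only on the areas of the faces of $l$. At a simple crossing surrounded by faces of areas $t_1,\dots,t_4$, it obeys the Kazakov--Kostov relation \cite{KK}
\begin{equation}\label{KK}
(\partial_{t_1}-\partial_{t_2}+\partial_{t_3}-\partial_{t_4})\E W_l=\E W_{l'}W_{l''}.
\end{equation}
This was proved by L\'evy \cite{Lev}; see \cite{Dah,DHK} for other proofs and \cite{DGHK} for surfaces. Shen, Smith and Zhu \cite{SSZ} obtained \eqref{KK} as a limit of the lattice equations, by means of Driver's explicit formula \cite{Dri}. They asked for the continuum equations in the presence of a Higgs field or in higher dimensions, and for a method less dependent on integrability.

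We solve the problem for the Higgs field in two dimensions. Three questions have to be answered.
\begin{enumerate}
\item Wilson loop expectations are no longer given by a formula in finitely many areas. Do they have area derivatives, and do the deformations converge to them?
\item The Higgs term is formally a distribution multiplied by its own covariant derivative, evaluated at a point. Does it converge, and is its limit expressed by continuum observables?
\item What becomes of \eqref{KK}?
\end{enumerate}

\subsection{Main results}

Points of $(0,1)^2$ are written $(x,t)$, and $t$ is called the height. A \emph{path} is a finite concatenation of horizontal segments and of graphs $t\mapsto(x(t),t)$ of continuous functions, traversed in either direction. To discretise it, we round the endpoints of the pieces down to the lattice. For each $t\in\eps\Z\cap(a,b]$, a graph over $[a,b]$ crosses the slab between heights $t-\eps$ and $t$ at the abscissa $x(t)$ rounded down. All remaining steps are horizontal. Paths under the sign $\E$ are discretised in this way.

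The first statement gives a meaning to the continuum quantities.

\begin{proposition}\label{p:limit}
Let $O$ be a finite product of Wilson loops, Higgs lines and split currents, in which the Higgs fields sit at distinct points. Then $\la O\ra:=\lim_{\eps\to0}\E O$ exists.
\end{proposition}

Continuum Higgs measures in two dimensions were constructed in \cite{BFS} in the Abelian case (see also \cite{BCCKM}), and by Bringmann, Cao, Hairer and Zhao \cite{BCHZ} in the non-Abelian case, through stochastic quantisation. We do not use these constructions, since we need control of derivatives at the lattice scale.

Let $l$ be based at $z$, and let $\square_\delta$ be the counterclockwise square of side $\delta$ with lower left corner $z$. Call the base point \emph{free} if $l$ avoids the interior of $\square_\delta$ for some $\delta>0$. For $u\in\{\pm\be_1,\pm\be_2\}$, let $l^s=[z+su,z]\,l\,[z,z+su]$ be the loop $l$ with its base point moved to $z+su$. Let $u^\perp$ be $u$ rotated clockwise by $90^\circ$.

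\begin{theorem}\label{t:main}
Let $N$, $\mfh$ and $P$ be arbitrary as above, and let $l$ be a loop.
\begin{enumerate}
\item[(a)] If the base point is free, there is a number $\cF(l)$ such that, as $\delta\to0$ and $\eps\to0$ respectively,
\[
\la W_{\square_\delta^{\pm1}l}\ra=\la W_l\ra+\delta^2\Big(\pm\cF(l)-\frac12\la W_l\ra\Big)+o(\delta^2),
\qquad
\E\frac{W_{\square_\eps l}-W_{\square_\eps^{-1}l}}{2\eps^2}\to\cF(l).
\]
\item[(b)] For $j=1,2$, the following limits exist and agree:
\[
J_j(l):=\lim_{\delta\to0}\la I^j_{l,\delta}\ra=\lim_{\eps\to0}\E I^j_{l,\eps}.
\]
\item[(c)] Let $0<a<b$. Suppose that the segment $[z+au,z+bu]$ lies in $(0,1)^2$ and has its endpoints off $l$. Suppose that $l$ meets it finitely many times, and is $C^1$ and transversal to it each time. Then, with $J=(J_1,J_2)$,
\begin{equation}\label{MM}
\cF(l^b)-\cF(l^a)=\int_a^bJ(l^s)\cdot u^\perp\dif s-\sum_{\text{crossings}}\operatorname{sgn}(\dot l\cdot u^\perp)\,\la W_{l'}W_{l''}\ra ,
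\end{equation}
where a crossing at $z+su$ splits $l^s$ as $l'l''$. Each term is the limit of the corresponding term in the sum of the equations \eqref{lattice} along the segment.
\end{enumerate}
\end{theorem}

Equation \eqref{MM} is the integrated form of
\[
(\partial_2,-\partial_1)\,\cF=J-\oint_l\delta^{(2)}(z-y)\,\la W_{l'}W_{l''}\ra\dif y ,
\]
which is the Makeenko--Migdal equation in its original local form, with a matter current. No smallness of the couplings is assumed. No counterterm appears in the equation, although the action needs the divergent terms \eqref{counter}. To our knowledge, this is the first proof of the continuum equation for a non-Abelian gauge theory that is not exactly solvable.

The next theorem answers the third question.

\begin{theorem}\label{t:cross}
Let $c$ be an arc of $l$ that is a graph over an open interval of heights and meets the rest of $l$ in finitely many points. For continuous $h$ with compact support in that interval, let $l_s$ be obtained by displacing $c$ horizontally by $sh(t)$ towards its right-hand side. Then
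\[
\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\la W_{l_s}\ra=\int h(t)\cD(t)\dif t ,
\]
where $\cD$ is bounded, and continuous away from the heights of those points. Suppose that at a simple crossing $v$ another non-horizontal arc of $l$ crosses $c$ from right to left. Then the limits of $\cD$ after and before $v$ along $c$ satisfy
\begin{equation}\label{cross}
\cD(v+)-\cD(v-)=\la W_{l'}W_{l''}\ra ,
\end{equation}
where $l',l''$ are the loops into which $l$ splits at $v$.
\end{theorem}

In the pure theory, $\cD(v+)=(\partial_{t_1}-\partial_{t_4})\E W_l$ and $\cD(v-)=(\partial_{t_2}-\partial_{t_3})\E W_l$. Thus \eqref{KK} survives the coupling exactly, provided that the areas are varied at the crossing. In Section~\ref{s:ext} we show that $J\not\equiv0$ whenever $G$ acts non-trivially on $\mfh$. We also show that for a fundamental Higgs field the continuum Wilson loops of axis-parallel polygons converge to the planar master field as $N\to\infty$.

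Here is the idea of the proof. We use the transfer operator \cite{Lus} in the axial gauge, as in the physics literature on two-dimensional chromodynamics \cite{tH,BG}. The gauge field becomes a Coulomb interaction, a loop becomes a family of moving charges, and an area derivative becomes an insertion of the electric field. We show that, after the subtraction \eqref{counter}, the Coulomb interaction is as regular as a Wick quartic in one space dimension. A lower bound follows from Nelson's comparison of cutoffs \cite{Nel,GJ} and localisation in the particle number, as used in \cite{LNSS}. We then prove higher order estimates in the spirit of \cite{Ros}, in discrete time and uniformly in $\eps$. They control the power $6/5$ of the free energy operator, while the current at a point needs any power above $1$.

Our estimates depend on the volume, so we do not treat the whole plane. We have not compared our limit with the measure of \cite{BCHZ}. The case of dimension $d\ge3$ is not addressed.

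\medskip
\noindent\textbf{Structure of the paper.}
Section~\ref{s:tools} sets up the transfer operator. Section~\ref{s:ren} renormalises the interaction, and Section~\ref{s:conv} proves the uniform estimates and Proposition~\ref{p:limit}. Theorems~\ref{t:main} and~\ref{t:cross} are proved in Section~\ref{s:loop}. Section~\ref{s:ext} contains the extensions.

\section{Notation and some basic tools}\label{s:tools}

Constants, including those in $\lesssim$, may depend on $N,\mfh,P$ and on the paths, but not on $\eps$. We fix $\kappa=1/100$.

\subsection{Fock space}

On the lattice, $\int\dif x$ denotes $\eps$ times the sum over the interior sites of a row, and $\int\dif p$ denotes $\eps$ times the sum over the plaquette centres $p=\eps/2,\dots,1-\eps/2$. The functions $b_k(x)=\sqrt2\sin\pi kx$, $1\le k<n$, are orthonormal for both. Put
\[
\nu_k=\frac2\eps\sin\frac{\pi k\eps}2,\qquad \sinh\frac{\eps\omega_k}2=\frac{\eps\nu_k}2,\qquad
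\mu_k=\nu_k\cosh\frac{\eps\omega_k}2,\qquad \mu_k'=\nu_k\Big/\cosh\frac{\eps\omega_k}2 .
\]
For $1\le k<n$, these four sequences lie between $k$ and $Ck$ and are uniformly Lipschitz in $k$. For fixed $k$ they tend to $\pi k$. We write a row of the Higgs field as $\phi=\sum q_kb_k$, and set
\begin{equation}\label{vacuum}
\Omega\propto\exp\Big(-\frac12\sum_k\mu_k|q_k|^2\Big),\qquad\|\Omega\|_{L^2}=1 .
\end{equation}

Consider the symmetric Fock space over $\ell^2(\mathbf N)\otimes\mfh_\C$, with $\mfh$-valued annihilation operators $a_k$ and second quantisation $\mathrm d\Gamma$. Let $\cN=\mathrm d\Gamma(1)$ and $\cM=\mathrm d\Gamma(k)$. The lattice operators act on the subspace generated by the modes $k<n$, on which $\cM\le\cN/\eps$. There we set
\[
H_0=\mathrm d\Gamma(\omega_k)\ge\cM\ge\cN,\qquad\Gamma=e^{-\eps H_0/2}.
\]
Hermite functions identify $L^2(\mathrm d\phi)$ with this subspace in two ways. In the \emph{row representation}, $q_k=(a_k+a_k^*)/\sqrt{2\mu_k}$ and $\Omega$ is the vacuum. In the \emph{slab representation}, the coordinates and their derivatives are
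\[
q_k'=(a_k+a_k^*)/\sqrt{2\mu_k'},\qquad\partial_k=\sqrt{\mu_k'/2}\,(a_k-a_k^*).
\]

Let $\cH^s$ be the space defined by the norms $\|\psi\|_{s,j}=\|(1+\cM)^s(1+\cN)^j\psi\|$, $j\ge0$. A family of operators is \emph{tame} from $\cH^s$ to $\cH^{s'}$ if for every $j$ there is $j'$ with $\|A\psi\|_{s',j}\lesssim\|\psi\|_{s,j'}$. Bounded subsets of $\cH^s$ are precompact in $\cH^{s'}$ for $s'<s$. Hence, to pass to the limit in a tame family applied to slightly more regular vectors, it suffices that its matrix elements in the occupation number basis converge.

We use two standard bounds for a Wick monomial $A$ of degree $r$ with kernel $c(k_1,\dots,k_r)$:
\begin{gather}
\|A\psi\|\lesssim\|c\|_{\ell^2}\,\|(1+\cN)^{r/2}\psi\|,\label{W1}\\
A\text{ is tame from $\cH^s$ to $\cH^{-s}$, with bound }\lesssim\|c/(\max_ik_i)^s\|_{\ell^2}\qquad(s\ge0).\label{W2}
\end{gather}
Both follow by moving the creation operators to the other side of the inner product and applying the Cauchy--Schwarz inequality, with $\sum_kk^{2s}\|a_k\psi\|^2=\la\psi,\mathrm d\Gamma(k^{2s})\psi\ra$.

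\subsection{The transfer operator}

Fix the gauge so that the horizontal bonds and the bonds of the left side carry the identity. In a given slab let $h_x$ be the upward parallel transport at abscissa $x$, that is, the inverse of the variable on the upward bond. Then $h_{x+\eps}=h_xQ_p^{-1}$, where $Q_p$ is the counterclockwise holonomy of the plaquette between, based on the lower row. We use the $Q_p$ as integration variables.

The passages of our paths through the slab are called \emph{strands}. The $i$th strand has a position $x_i$ and carries one of the representations $\C^N$, $\overline{\C^N}$, $\mfh_\C$, with generators $L_\alpha^{(i)}$. The tensor product of these is the \emph{colour space}, and we tensor the Fock space with it. On a Wilson loop, $L_\alpha^{(i)}$ inserts $-L_\alpha$ if the strand is traversed upwards and $L_\alpha$ otherwise.

An observable is evaluated by applying $\bigotimes_ih_{x_i}$ in each slab and a linear map between the colour spaces in each row. This map is the identity except in finitely many rows, called \emph{events}. At an event it is a fixed linear map, multiplied by the components of the Higgs fields inserted in that row. We call such data a \emph{diagram}. A sequence of diagrams \emph{converges} if
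\begin{itemize}
\item the linear maps are fixed and the heights of the events converge;
\item the strand positions converge at almost every height;
\item the Higgs insertions converge to distinct points, and those with the same limiting height lie in the same row.
\end{itemize}

Let $R_p(g)$ be the unitary operator that rotates by $g$ all Higgs variables and all strands to the right of $p$. The rotation by $(h_x)$ is the ordered product of the $R_p(Q_p^{-1})$. Its average is
\[
\Xi=\prod_p\Xi_p,\qquad\Xi_p=\int R_p(Q^{-1})S^\eps(Q)\dif Q .
\]
The $\Xi_p$ commute because $S^\eps$ is a class function. They satisfy $0\le\Xi_p\le1$ because $S^\eps$ is positive definite.

The vertical bonds contribute the Gaussian convolution $e^{\eps\Delta_q/2}$, which commutes with all rotations. By Mehler's formula, $e^{\eps\Delta_q/4}e^{-\eps\sum\nu_k^2|q_k|^2/4}$, viewed as a map from the row to the slab representation, is a constant multiple of $\Gamma$. So, up to a constant, one slab contributes
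\begin{equation}\label{T}
T=B\,\Gamma\,\Xi\,\Gamma B,\qquad B=e^{-\eps V/2},\qquad V=\int P_\eps(\phi(x))\dif x-c_\eps .
\end{equation}
Here $V$ is in the row representation, $\Xi$ is in the slab representation, and $c_\eps$ is chosen below. The expectation of a diagram is
\begin{equation}\label{amp}
Z_\eps^{-1}\la\Omega,A_r\cdots A_1\Omega\ra ,
\end{equation}
where the $A_i$ are the operators $T$ and the event maps in order of height, and $Z_\eps=\la\Omega,T^n\Omega\ra$ is computed without strands.

\subsection{The electric field}

Let $\theta(p)$ be multiplication by $1_{x>p}$. Summing cosines gives its matrix in the basis $(b_k)$:
\begin{equation}\label{theta}
\theta_{kl}(p)=\frac{\sin\pi(k+l)p}{\nu_{k+l}}-\frac{\sin\pi(k-l)p}{\nu_{k-l}}\quad(k\ne l),
\qquad|\nu_{k\pm l}|\gtrsim|k-l| .
\end{equation}
The \emph{electric field} is the skew-adjoint generator of $R_p$,
\[
E^\alpha(p)=-\sum_{k,l}\theta_{kl}(p)\la L_\alpha q_k',\partial_l\ra+\sum_{x_i>p}L_\alpha^{(i)}=D^\alpha(p)+\widehat E^\alpha(p).
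\]
Here $D^\alpha(p)=\mathrm d\Gamma(\theta(p)\otimes L_\alpha)+\sum_{x_i>p}L_\alpha^{(i)}$, and the antisymmetry of $L_\alpha$ gives
\begin{equation}\label{Ehat}
\widehat E^\alpha(p)=\sum_{k\ne l}\frac{\theta_{kl}(p)}{\sqrt{\mu_k'\mu_l'}}\Big[\frac{\mu_l'-\mu_k'}4\big(\la L_\alpha a_k^*,a_l^*\ra-\la L_\alpha a_k,a_l\ra\big)+\frac{(\sqrt{\mu_k'}-\sqrt{\mu_l'})^2}2\la a_k^*,L_\alpha a_l\ra\Big].
\end{equation}
By \eqref{theta}, the kernels of $\widehat E^\alpha(p)$ are combinations of $e^{i\pi(\pm k\pm l)p}$ with coefficients $O((kl)^{-1/2})$.

The projection $\theta(p)$ is bounded on $\ell^2$ with weight $k^s$ for $0\le s<\frac12$. Indeed, conjugation by the weight changes its kernel by $O(|(k/l)^s-1|/|k-l|)$, and Schur's test applies with the test function $k^{-1/2}$. On $m$ particles, $(1+\cM)^{2s}$ and $1+\mathrm d\Gamma(k^{2s})$ are comparable up to a power of $m+1$. So $D^\alpha(p)$ is tame on $\cH^s$ for these $s$. With \eqref{W1} and \eqref{W2} we obtain
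\begin{equation}\label{Ebound}
\|E^\alpha(p)\psi\|\lesssim\sigma\|(1+\cN)\psi\|,\qquad E^\alpha(p)\text{ is tame from $\cH^\kappa$ to $\cH^{-\kappa}$}.
\end{equation}
The matrix elements of the Higgs part of $E^\alpha(p)$ converge uniformly in $p$ to continuous functions. We use the same symbols for lattice operators and their limits.

\section{Renormalisation lemma}\label{s:ren}

Define the Coulomb energy and the total interaction by
\[
\cC=-\frac12\int\sum_\alpha E^\alpha(p)^2\dif p\ge0,\qquad U=\cC+V .
\]
Choose $c_\eps$ so that $\la\Omega,U\Omega\ra=0$ when there are no strands. Then $|c_\eps|\lesssim\sigma^2$, and hence $V\ge-C\sigma^2$.

\begin{lemma}\label{l:ren}
The following hold uniformly in the positions of the strands.
\begin{enumerate}
\item[(a)] $U$ changes $\cN$ by at most $4$, satisfies $\|U\psi\|\lesssim\|(1+\cN)^2\psi\|$, and is tame on $\cH^s$ for $0\le s\le\frac14$. Its matrix elements converge if $\eps\to0$ and the positions converge.
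\item[(b)] $U\ge-\cN-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ run over powers of two. Call $A=\sum_KA_K$ \emph{regular} if $A_K$ changes $\cN$ by at most $4$ and $\cM$ by at most $CK$, and
\begin{equation}\label{regular}
\|A_K\psi\|\lesssim K^{-2/5}\|(1+\cN)^2\psi\| .
\end{equation}
Conjugating $A_K$ by $(1+\cM)^s$ costs a factor $CK^s$, as one sees by decomposing $\cM$ dyadically. So regular operators are tame on $\cH^s$ for $0\le s\le\frac14$.

\emph{Step 1: local monomials.} A \emph{local monomial} is a Wick monomial of degree $1\le r\le4$ with kernel
\[
c(k_1,\dots,k_r)\,(k_1\cdots k_r)^{-1/2}\int w(x)e^{i\pi(\pm k_1\pm\dots\pm k_r)x}\dif x,\qquad|c|\lesssim1,
\]
where the integral is over sites or over plaquette centres. Let $A_K$ be the part with $\max k_i\in[K,2K)$. Bessel's inequality in the largest index bounds the $\ell^2$ norm of its kernel by
\begin{equation}\label{bessel}
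C\|w\|_{L^2}K^{-1/2}\log^{3/2}(2K).
\end{equation}
By \eqref{W1}, a local monomial with $\|w\|_{L^2}\lesssim1$ is regular.

\emph{Step 2: the potential.} For $2\le\Lambda\le n$, a superscript $\Lambda$ on $\phi$ or $\widehat E$ means that only the modes $k<\Lambda$ are kept. Put
\[
s_\Lambda=\sum_{j<\Lambda}\frac{\mu_j'}{2\nu_j^2},\qquad \mathsf M^\Lambda=\frac12\sum_\alpha\sum_{k<\Lambda}\wick{|L_\alpha q_k|^2}.
\]
The vacuum variance of a component of $\phi(x)$ is $\sum_k(1-\cos2\pi kx)/(2\mu_k)$; write it as $\sigma+w(x)$. Subtracting $\sum1/(2\pi k)$ from $s_n$ or from $\sum1/(2\mu_k)$ leaves a Riemann sum of a continuous function. Hence $s_n-\sigma$ converges, and $w$ is bounded in $L^2$ and converges weakly. Re-expressing the Wick ordering gives
\[
V=V_0^n-s_n\mathsf M^n+\text{const},\qquad
V_0^\Lambda=\int\wick{\big(P+\tfrac12w(x)\Delta P\big)(\phi^\Lambda(x))}\dif x+(s_n-\sigma)\mathsf M^\Lambda ,
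\]
where we omit the constant term from $V_0^\Lambda$. By Step 1, $V_0^\Lambda$ is regular.

\emph{Step 3: the terms containing $D$.} The operator $\int D^\alpha(p)^2\dif p$ has the properties in (a), by Section~\ref{s:tools}. Next we show that $\int D^\alpha\widehat E^{\alpha,\Lambda}\dif p$ is regular. The other cross term is its adjoint.

By \eqref{theta},
\[
\int\theta_{kl}(p)D^\alpha(p)\dif p=\mathrm d\Gamma(f_{kl}\otimes L_\alpha)+\sum_if_{kl}(x_i)L_\alpha^{(i)},
\]
where $f_{kl}$ is multiplication by
\[
f_{kl}(x)=\frac{1-\cos\pi(k+l)x}{\nu_{k+l}^2}-\frac{1-\cos\pi(k-l)x}{\nu_{k-l}^2}=O(|k-l|^{-2}).
\]
This multiplication changes a mode number by at most $k+l$. So the $(k,l)$ term changes $\cM$ by $O(k+l)$, and by \eqref{Ehat} its coefficient has size $|k-l|^{-1}(kl)^{-1/2}$.

Each such term either has $a_l$ on the far right or contains $a_k^*a_l^*$. In the second case we commute $\mathrm d\Gamma(f_{kl}\otimes L_\alpha)$ to the right. Every resulting term then has $a_k^*$ or $a_l^*$ on the far left. On vectors with at most $m$ particles, sums $\sum_kY_ka_k$ and $\sum_ka_k^*Y_k$ have norm $\lesssim\sqrt{m+1}\,(\sum\|Y_k\|^2)^{1/2}$, the norms of $Y_k$ being taken on those vectors. Apply this for each fixed value of $i=k-l$. The part with $\max(k,l)\in[K,2K)$ then has norm
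\[
\lesssim(m+1)^2\sum_{0<|i|<2K}|i|^{-1}\big(K^{-1}\log2K\big)^{1/2},
\]
which gives \eqref{regular}.

\emph{Step 4: the square of $\widehat E$.} Apply Wick's theorem to $-\frac12\int\sum_\alpha(\widehat E^{\alpha,\Lambda})^2\dif p$. The uncontracted part is a sum of local monomials. The double contraction is a constant $e_\Lambda=O(\log^2\Lambda)$. What remains is $\sum_{j<\Lambda}C_j$, where $C_j$ is the single contraction through the mode $j$. Each $C_j$ is a sum of local monomials of degree two with $\|w\|_{L^2}\lesssim1/j$.

For $j\ge2k$, \eqref{theta} gives $\theta_{kj}(p)=\sqrt2\,\nu_j^{-1}\cos(\pi jp)\,b_k(p)+O(k/j^2)$. So the part of $\widehat E^\alpha(p)$ that involves the modes $k$ and $j$ is
\[
-\sqrt2\,\nu_j^{-1}\cos(\pi jp)\,b_k(p)\,\la L_\alpha q_k',\partial_j\ra ,
\]
up to a quadratic expression with coefficients $O(1/j)$. The contraction of $\partial_j$ with itself is $-\mu_j'/2$. Hence, for $j\ge2\max(k,l)$, the $(k,l)$ part of $C_j$ is
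\[
\frac{\mu_j'}{4\nu_j^2}\int(1+\cos2\pi jp)\,b_k(p)b_l(p)\dif p\;\sum_\alpha\wick{\la L_\alpha q_k',L_\alpha q_l'\ra},
\]
up to coefficients $O(j^{-3/2})$. The term with $\cos2\pi jp$ vanishes unless $2j\pm k\pm l\in2n\Z$, which happens for a bounded number of $j$. Let $\mathsf M'^{\Lambda}$ be $\mathsf M^\Lambda$ with $q'$ in place of $q$. We conclude that, for $2\max(k,l)\le j_0\le\Lambda$,
\begin{equation}\label{tail}
\text{the $(k,l)$ coefficients of }\sum_{j_0\le j<\Lambda}C_j-(s_\Lambda-s_{j_0})\mathsf M'^{\Lambda}\text{ are }O(j_0^{-1/2}).
\end{equation}

On the block $\max(k,l)\in[K,2K)$ take $j_0=\min(\Lambda,(4K)^4)$. The tail \eqref{tail} is then empty or has $\ell^2$ norm $O(1/K)$. By \eqref{bessel}, the terms with $j<j_0$, and $s_{j_0}\mathsf M'^\Lambda$, have $\ell^2$ norm $O(K^{-1/2}\log^{5/2}2K)$. Finally $1/\mu_k'-1/\mu_k=O(\eps^2k)$, so $s_\Lambda(\mathsf M'^\Lambda-\mathsf M^\Lambda)$ contributes
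\[
O(\sigma\eps^2K^{3/2})=O(\eps^{1/20}K^{-2/5}).
\]
Thus $\sum_{j<\Lambda}C_j-s_\Lambda\mathsf M^\Lambda$ is regular, uniformly in $\Lambda$.

For $\Lambda=n$, Steps 2--4 give the bounds in (a). The matrix elements of the single contractions converge by \eqref{tail}, on letting $\eps\to0$ and then $j_0\to\infty$. Those of the other terms converge by their explicit form.

\emph{Step 5: the lower bound.} Set
\[
U^\Lambda=-\frac12\int\sum_\alpha(D^\alpha+\widehat E^{\alpha,\Lambda})^2\dif p-e_\Lambda-s_\Lambda\mathsf M^\Lambda+V_0^\Lambda ,
\]
so that $U^n=U$. The first term is non-negative. The others form a multiplication operator, the integral of a function bounded below by $c|\phi^\Lambda(x)|^4-C(\log^2\Lambda+w(x)^2)$. Therefore
\begin{equation}\label{cutoff}
U^\Lambda\ge-C\log^2\Lambda,\qquad\|(U-U^\Lambda)\psi\|\lesssim\Lambda^{-1/20}\|(1+\cN)^2\psi\| .
\end{equation}
To see the second bound, use \eqref{regular} for the blocks with $(4K)^4>\Lambda$. In the other blocks the two operators differ only by \eqref{tail}, taken over $\Lambda\le j<n$, and by the terms of size $\eps^{1/20}\le\Lambda^{-1/20}$.

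With $\Lambda=\min(n,(m+2)^{40})$, we obtain $U\ge-C\log^2(m+2)$ on vectors with $\cN\le m$. Take a smooth dyadic partition of unity $\sum_i\chi_i(\cN)^2=1$. Then
\begin{equation}\label{IMS}
U=\sum_i\chi_iU\chi_i+\frac12\sum_i[\chi_i,[\chi_i,U]] .
\end{equation}
Where $\cN\approx m$, the operator $U$ has norm $O(m^2)$ and each commutator gains $O(1/m)$. So the last sum is bounded. This gives $U\ge-C\log^2(\cN+2)$, and (b) follows.
\end{proof}

\section{Uniform estimates for the transfer operator}\label{s:conv}

Let $m_\eps=\eps^{-\kappa}$. A vector is \emph{low} if it has at most a fixed multiple of $m_\eps$ particles. An operator $A$ is \emph{almost banded} if for every $M$ there is $r$ with
\[
\|1_{|\cN-m|>r}\,A\,1_{\cN=m}\|\lesssim\eps^M\qquad\text{for }m\lesssim m_\eps .
\]
This property is stable under finite products of operators whose norms are polynomial in $1/\eps$.

Under $S^\eps$, the logarithm $Y=\sum Y^\alpha L_\alpha$ of $Q$ has a symmetric law. Laplace's method (compare \cite[Lemma 3.1]{SSZ}) gives
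\begin{equation}\label{laplace}
\int|Y|^MS^\eps\dif Q\lesssim\eps^M,\qquad\int Y^\alpha Y^\beta S^\eps\dif Q=\eps^2\delta_{\alpha\beta}+O(\eps^4).
\end{equation}

\begin{lemma}\label{l:step}
The operator $T$ is almost banded and satisfies $0\le T\le1+C\eps$. On low vectors,
\begin{equation}\label{step}
T=\Gamma(1-\eps U)\Gamma+O(\eps^{4/3}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Ebound}, the remainder of order $M$ in the Taylor expansion of the unitary $R_p(e^{-Y})$ is $O((|Y|\eps^{-2\kappa})^M)$ on low vectors. By \eqref{laplace}, $\xi_p=1-\Xi_p$ is therefore almost banded, and on low vectors it equals $-\frac12\eps^2\sum_\alpha E^\alpha(p)^2+O(\eps^{4-8\kappa})$.

Expand $\Xi=\prod_p(1-\xi_p)$ in elementary symmetric polynomials. The $\xi_p$ commute and lie in $[0,1]$, so the remainder is dominated by the first omitted polynomial. On low vectors the polynomial of degree $M$ is $O(\eps^{(1-4\kappa)M})$. So $\Xi$ is almost banded and equals $1-\eps\cC+O(\eps^{2-8\kappa})$ on low vectors.

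Similarly, $\eps V\ge-1$, and $V^M=O(\eps^{-4\kappa M})$ on low vectors. So $B$ is almost banded and equals $1-\eps V/2+O(\eps^{2-8\kappa})$ there. Moving $\Gamma$ through the block $V_K$ multiplies its kernel by $1+O(\eps K)$. On low vectors this gives
\[
[\Gamma,V]=O\Big(\sigma m_\eps^2\sum_{K\le n}\eps K^{3/5}\Big)=O(\eps^{1/3}).
\]
Inserting these expansions in \eqref{T} proves \eqref{step}.

Positivity of $T$ is clear. For the upper bound, take smooth functions $\chi,\bar\chi$ of $\cN/m_\eps$ with $\chi^2+\bar\chi^2=1$, where $\chi=1$ on $[0,\frac12]$ and $\bar\chi=1$ on $[1,\infty)$. Apply the identity \eqref{IMS} to $T$, writing the second double commutator with $1-\bar\chi$. In each term of the double commutators, $T$ stands next to a cutoff to low vectors. So \eqref{step} applies, and these commutators are $O(\eps)$ as in Step 5 above.

By \eqref{step} and Lemma~\ref{l:ren}(b),
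\[
\chi T\chi\le\chi^2e^{-\eps\cN}(1+\eps\cN)+C\eps\le\chi^2+C\eps .
\]
Finally, for a unit vector $\psi$ with $\cN\ge m_\eps/2$ and small $\eps$,
\[
\la\psi,T\psi\ra\le\|\Gamma B\psi\|^2\le e^{-\eps m_\eps/4}\|B\psi\|^2+\|1_{\cN\le m_\eps/4}B\psi\|^2\le e^{-\eps m_\eps/4+C\eps\sigma^2}+O(\eps^2)\le1 .\qedhere
\]
\end{proof}

Let $\Pi=1_{\cN\le m_\eps}$. Given a large $M$, let $\widetilde T$ be the part of $\Pi T\Pi$ that changes $\cN$ by at most $r$, where $r$ is chosen so that $\|\widetilde T-\Pi T\Pi\|\lesssim\eps^M$. We work on the range of $\Pi$ and write
\begin{equation}\label{Utilde}
\widetilde T=\Gamma^2-\eps\widetilde U,\qquad\widetilde U=\Pi\Gamma U\Gamma\Pi+O(\eps^{1/3}).
\end{equation}
The error changes $\cN$ by at most $r$. Since $\cM\le\cN/\eps$, it is tame from $\cH^0$ to $\cH^{1/4}$ with bound $O(\eps^{1/12})$. Thus $\widetilde U$ is tame on $\cH^0$ and on $\cH^{1/4}$.

\begin{proposition}\label{p:reg}
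Let $\mathcal U=\widetilde T_m\cdots\widetilde T_1$ with $m\eps\le1$, where the strand positions may depend on the step.
\begin{enumerate}
\item[(a)] $\mathcal U$ is tame on $\cH^0$ and on $\cH^{6/5}$. If $m\eps$ is bounded below, it is tame from $\cH^{-1/2}$ to $\cH^{6/5}$.
\item[(b)] Suppose that the positions converge at almost every height, and that the initial vectors converge and are bounded in $\cH^{6/5}$. Then the evolved vectors converge in $\cH^s$ for every $s<6/5$, uniformly in time, to the unique solution bounded in $\cH^{6/5}$ of
\begin{equation}\label{evol}
\dot\psi=-(\pi\cM+U(t))\psi .
\end{equation}
At positive times, convergence also holds for convergent initial vectors bounded in $\cH^{-\kappa}$.
\item[(c)] Replacing each $T$ by $\widetilde T\Pi$ changes the numerator of \eqref{amp} by $O(\eps^{M-C})$, where $C$ depends only on the number of Higgs insertions.
\end{enumerate}
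\end{proposition}

\begin{proof}
(a) Let $\varrho=(1+\cN)^j$ and $Y=\varrho\widetilde T\varrho^{-1}-\widetilde T$. The block of $\widetilde T$ between particle numbers $i\ne i'$ has norm $O(\eps(1+i)^2)$. In $Y$ it is multiplied by $\varrho_i/\varrho_{i'}-1=O((1+i)^{-1})$. In $Y+Y^*$ it is multiplied by $\varrho_i/\varrho_{i'}+\varrho_{i'}/\varrho_i-2=O((1+i)^{-2})$. So $\|Y\|\lesssim\eps m_\eps$ and $\|Y+Y^*\|\lesssim\eps$. The operator $\widetilde T$ is self-adjoint with spectrum in $[-C\eps,1+C\eps]$, and hence
\[
\|(\widetilde T+Y)\psi\|^2\le\|\widetilde T\psi\|^2+\|(1-\widetilde T)\psi\|^2+2\operatorname{Re}\la\psi,Y\psi\ra+2\|Y\psi\|^2\le(1+C\eps)\|\psi\|^2 .
\]
This proves tameness on $\cH^0$.

For $a\ge0$, the operator $\Gamma^{2i}$ is tame from $\cH^s$ to $\cH^{s+a}$ with bound $\lesssim((i+1)\eps)^{-a}$. For $i=0$ this uses $\cM\le\cN/\eps$. We apply this in the two Duhamel formulas
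\begin{equation}\label{duhamel}
\mathcal U-\Gamma^{2m}=-\eps\sum_{i=1}^m\Gamma^{2(m-i)}\widetilde U_i\widetilde T_{i-1}\cdots\widetilde T_1
=-\eps\sum_{i=1}^m\widetilde T_m\cdots\widetilde T_{i+1}\widetilde U_i\Gamma^{2(i-1)} .
\end{equation}
The first, with $a=\frac14$, improves a bound in $\cH^0$ to one in $\cH^{1/4}$. Used again with $a=\frac{19}{20}$, it gives the bound in $\cH^{6/5}$. The second, with $a=\frac12$, gives tameness from $\cH^{-1/2}$ to $\cH^0$ over a time bounded below. Dividing the time interval into three parts proves the last claim.

(b) By (a) and \eqref{Utilde}, the evolved vectors are bounded in $\cH^{6/5}$ and uniformly Lipschitz in time in $\cH^0$. So they are precompact in the stated sense. By Lemma~\ref{l:ren}(a), every limit point solves \eqref{evol}. By Lemma~\ref{l:ren}(b), the difference $\psi$ of two solutions obeys $\frac{\mathrm d}{\mathrm dt}\|\psi\|^2\le C\|\psi\|^2$, which gives uniqueness. The last claim follows from (a), by approximating the initial vectors in $\cH^{-1/2}$ by finite combinations of basis vectors.

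(c) Replace the factors one at a time, from the bottom. The factors above the current one have total norm at most $\eps^{-C}$. This follows from Lemma~\ref{l:step} and from the quartic decay of $B$, which absorbs each Higgs insertion at the cost of a power of $\eps$. The vector $\psi$ on which the current factor acts is low. By (a) and \eqref{W1}, each of its norms $\|\psi\|_{0,j}$ is bounded by a power of $\sigma$. Hence its component in $\cN\ge m_\eps/2$ is smaller than any power of $\eps$, and $(T-\widetilde T\Pi)\psi=O(\eps^{M-1})$.
\end{proof}

We always take $M$ so large that the error in (c) is negligible. For the same reason as in (c), factors $\Pi$ may be inserted or removed freely.

\begin{proof}[Proof of Proposition~\ref{p:limit}]
We prove more generally that \eqref{amp} converges along every convergent sequence of diagrams.

A product of Higgs fields at distinct points of one row is a sum of Wick monomials with kernels $O(\prod k_i^{-1/2})$, multiplied by contractions $\sum_kb_k(x)b_k(y)/(2\mu_k)$. The contractions converge, by summation by parts. By \eqref{W2}, such a product is tame from $\cH^\kappa$ to $\cH^{-\kappa}$, and its matrix elements converge. Proposition~\ref{p:reg}, applied between consecutive events, now gives convergence of the numerator and of $Z_\eps$.

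By Jensen's inequality and \eqref{step}, $Z_\eps\ge\la\Omega,T\Omega\ra^n=(1+O(\eps^{4/3}))^n$. So $Z:=\lim Z_\eps\ge1$.
\end{proof}

\section{Convergence of the loop equations}\label{s:loop}

We cut \eqref{amp} at a given height, and write $\psi$ and $\psi'$ for the vectors arriving from below and from above. If the parts of the diagram below and above contain no Higgs field, both are bounded and convergent as in Proposition~\ref{p:reg}(b).

\subsection{Deformations and area derivatives}

Move the $i$th strand of a Wilson loop from $x$ to $x'>x$. By the definition of $\cC$ and \eqref{magic}, this changes $U$ by
\begin{equation}\label{move}
-\int_x^{x'}\Big(\sum_\alpha E^\alpha(p)L_\alpha^{(i)}-\frac12\Big)\dif p ,
\end{equation}
where $E^\alpha(p)$ does not include that strand. By \eqref{Ebound}, this identity passes to the limit as an identity of forms on $\cH^\kappa$. If two continuum diagrams differ only in their strand positions, then by \eqref{evol} the second expectation minus the first equals
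\begin{equation}\label{diff}
-Z^{-1}\int\la\psi_1'(t),(U_2(t)-U_1(t))\psi_2(t)\ra\dif t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
Let $z=(x,t)$. Let $\tau_\alpha$ be the event map at height $t$ in the diagram of $\tr(L_\alpha Q_l)$, and define
\begin{equation}\label{F}
\cF(l)=-Z^{-1}\sum_\alpha\la\psi',E^\alpha(x+)\tau_\alpha\psi\ra .
\end{equation}
Here $E^\alpha(x+)$ includes the strands that start from height $t$ strictly to the right of $x$.

The loop $\square_\delta^{\pm1}l$ has two more strands than $l$, at $x$ and $x+\delta$, between heights $t$ and $t+\delta$. If both are placed at $x$, the observable becomes $W_l$. Apply \eqref{move} and \eqref{diff}. No other strand enters the square, the Higgs part of $E^\alpha(p)$ is continuous in $p$, and the vectors are equicontinuous in time in $\cH^\kappa$. The generator on the moved strand inserts $\mp L_\alpha$. This gives the expansion in $\delta$.

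On the lattice, let $p=\square_\eps$ and write $(Q_p-Q_p^{-1})/(2\eps^2)=\sum F^\alpha L_\alpha$. The deformation term is the sum over $\alpha$ of the expectations with event map $\tau_\alpha$ and with one factor $\Xi_p$ replaced by
\[
\int F^\alpha(Q)R_p(Q^{-1})S^\eps(Q)\dif Q .
\]
This operator has norm $O(\eps^{-2})$. As in Lemma~\ref{l:step}, it is almost banded, and by \eqref{laplace} it equals $-E^\alpha(p)+O(\eps)$ on low vectors. On low vectors, $B$ and any product of the other $\Xi_{p'}$ are $1+O(\eps^{1-4\kappa})$. So the modified step is $-\Gamma E^\alpha(p)\Gamma+O(\eps^{1/2})$ there, and the proof of Proposition~\ref{p:reg}(c) still applies.

Since the base point is free, for small $\eps$ the strands to the right of $p$ are those counted in \eqref{F}. Now \eqref{Ebound} and Proposition~\ref{p:reg}(b) give convergence to $\cF(l)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cross}]
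Let $c$ be strand $1$, at position $x_1(t)$. Put $\eta_i=1$ if strand $i$ is traversed upwards and $\eta_i=-1$ otherwise. The displacement is $\eta_1sh(t)$. As $s\to0$, the vectors for $l_s$ converge to those for $l$ in $\cH^\kappa$, by the compactness and uniqueness argument of Proposition~\ref{p:reg}(b). So \eqref{move}, \eqref{diff} and dominated convergence give the derivative, with
\begin{equation}\label{D}
\cD(t)=\eta_1Z^{-1}\Big\la\psi'(t),\Big(\sum_\alpha E^\alpha(x_1(t)+)L_\alpha^{(1)}-\frac12\Big)\psi(t)\Big\ra .
\end{equation}

The Higgs part of this expression is continuous in $t$. A horizontal piece or a turning point of $l$ that does not meet $c$ gives a $G$-equivariant map between strands on one side of $c$. Such a map commutes with the insertion in \eqref{D}. So $\cD$ can jump only where $l$ meets $c$.

At $v$, call the other arc strand $2$. By \eqref{magic}, inserting $\sum_\alpha L_\alpha^{(2)}L_\alpha^{(1)}$ at $v$ turns $W_l$ into $-\eta_1\eta_2W_{l'}W_{l''}$. Near $v$, strand $2$ therefore contributes
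\[
-\eta_2\,1_{x_2(t)>x_1(t)}\la W_{l'}W_{l''}\ra+o(1)
\]
to $\cD$. The arc $c$ passes from the left to the right of strand $2$, so the indicator changes by $-\eta_2$. This proves \eqref{cross}.
\end{proof}

\subsection{The Higgs terms}

The next lemma contains Theorem~\ref{t:main}(b): take either $\delta=\eps$, or $\eps\to0$ before $\delta\to0$.

\begin{lemma}\label{l:current}
The expectation $\E I^j_{l,\delta}$ has a limit as $\eps,\delta\to0$ jointly, with $\delta$ a positive multiple of $\eps$. For $\delta=\eps$ it is bounded uniformly over the loops $l^s$, $a\le s\le b$, when $\be_j\perp u$.
\end{lemma}

\begin{proof}
A Wick quadratic with kernel
\begin{equation}\label{curkernel}
O\big((k+l)(kl)^{-1/2}\big)
\end{equation}
is tame from $\cH^s$ to $\cH^{-s}$ for every $s>1$, by \eqref{W2}. This is where we need the exponent $6/5$.

\emph{The case $j=1$.} The insertion is $\delta^{-1}\sum_\alpha\la\phi(x),L_\alpha(\phi(x+\delta)-\phi(x))\ra\tau_\alpha$. Its contraction vanishes because $L_\alpha$ is antisymmetric on $\mfh$. Its kernel obeys \eqref{curkernel} and converges pointwise. Proposition~\ref{p:reg} gives both claims.

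\emph{The case $j=2$.} For $f=\sum f_kb_k$, let $\Phi(f)$ be multiplication by the $\mfh$-valued variable $\sum f_kq_k'$. It adds a factor $\mfh_\C$ to the colour space. Both $\Phi(f)$ and its adjoint are tame on $\cH^\kappa$ with bound $\lesssim|f|_*$, where $|f|_*^2=\sum k^{2\kappa-1}f_k^2$. Put
\[
f^r_k=c_k^rb_k(x),\qquad c_k^r=e^{-r\omega_k}(\mu_k'/\mu_k)^{1/2}.
\]
Then $\Phi:=\Phi(f^0)$ is the Higgs field at $x$, and $|f^r|_*\lesssim(r+\eps)^{-\kappa}$.

We absorb the event map $\sum_\alpha\tau_\alpha\otimes L_\alpha$ into $\psi$, which then has an extra factor $\mfg_\C$, located at $x$. Let $\iota(X\otimes v)=-Xv$ for $X\in\mfg$, $v\in\mfh$; this map is $G$-equivariant. With $m=\delta/\eps$, we must study
\[
\delta^{-1}\la\Phi\psi',\widetilde T_m\cdots\widetilde T_1\,\iota\,\Phi\psi\ra .
\]
The $\widetilde T_i$ have an additional strand $\mfh_\C$ at $x$, and $\psi'$ is taken at height $t+\delta$. For small $\delta$ there is no event in between.

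Substitute the second formula of \eqref{duhamel} into the first. All norms $\|\Gamma^{2i}\Phi\psi\|_{0,j}$ are $O(((i+1)\eps)^{-\kappa})$, and likewise for $\psi'$. So the terms with two factors $\widetilde U$ contribute $O(\delta^{1-2\kappa})$. Two terms remain.

\emph{The free term.} Let $g_k=e^{-\delta\omega_k}$ and $\mathsf G=e^{-\delta H_0}$. Commute the creation operators to the left and use the antisymmetry of $L_\alpha$. This expresses $\la\phi(x),\mathsf GL_\alpha\phi(x)\ra$ as
\[
\sum_{k,l}\frac{b_k(x)b_l(x)}{2\sqrt{\mu_k\mu_l}}\Big[(1-g_kg_l)\la a_k^*,\mathsf GL_\alpha a_l\ra+\frac{g_k-g_l}2\big(\mathsf G\la a_k,L_\alpha a_l\ra-\la a_k^*,L_\alpha a_l^*\ra\mathsf G\big)\Big].
\]
After division by $\delta$, the kernels obey \eqref{curkernel} and converge pointwise. The contraction $\mathsf G$ does not affect \eqref{W2} and tends strongly to $1$. So the free term converges.

\emph{The first order term.} We show that it tends to zero. By \eqref{Utilde}, up to $O(\eps^{1/3-2\kappa})$ it is the average over $r=\eps/2,3\eps/2,\dots,\delta-\eps/2$ of
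\[
-\la e^{-r'H_0}\Phi\psi',U'\iota\,e^{-rH_0}\Phi\psi\ra,\qquad r'=\delta-r .
\]
Here $U'$ includes the additional strand.

Since $\psi$ is bounded in $\cH^{6/5}$, we have $e^{-rH_0}\Phi\psi=\Phi(f^r)\psi+O(r^{1/2})$ in $\cH^0$. Indeed, for the creation part the difference is that part of $\Phi(f^r)$ applied to $(e^{-rH_0}-1)\psi=O(r)$. The annihilation part of $\Phi$ is tame from $\cH^{6/5}$ to $\cH^1$, and $|f^r_k-f^0_k|\lesssim rk$, so its error is $O(r)$. The same holds for $\psi'$. Up to an error whose average is $O(\delta^{1/2-\kappa})$, we are left with
\begin{equation}\label{first}
\la\Phi(f^{r'})\psi',U'\iota\,\Phi(f^r)\psi\ra .
\end{equation}

We now use gauge covariance. Let $U$ and $E^\alpha$ refer to the colour space of $\psi$, with the same positions as in $U'$ for the other strands. The definition of the electric field gives
\[
E'^\alpha(p)\,\iota\,\Phi(f^r)-\iota\,\Phi(f^r)E^\alpha(p)=\iota\,L_\alpha\Phi(f^r_p),\qquad f^r_p(y)=(1_{x>p}-1_{y>p})f^r(y).
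\]
Also $V$ commutes with $\Phi(f^r)$. By \eqref{Ebound}, \eqref{first} therefore equals
\begin{equation}\label{first2}
\la\psi',\Phi(f^{r'})^*\iota\,\Phi(f^r)U\psi\ra+O\Big(r'^{-\kappa}\int|f^r_p|_*\dif p\Big).
\end{equation}
By antisymmetry, $\Phi(f^{r'})^*\iota\,\Phi(f^r)$ is a Wick quadratic with kernel $O(\min(1,\delta(k+l))(kl)^{-1/2})$. Since $U\psi$ is bounded in $\cH^{1/4}$, the first term of \eqref{first2} tends to zero by \eqref{W2}.

For the second term, note that $\|f^r\|_{L^2}\lesssim r^{-1/2}$ and $|c^r_{k+1}-c^r_k|\lesssim re^{-rk}$. The function $(\cos\pi y-\cos\pi x)f^r(y)$ has coefficients $\frac12\sum_\pm(c^r_{k\pm1}-c^r_k)b_{k\pm1}(x)$. As $x$ stays away from the boundary, it follows that $\|(y-x)f^r\|_{L^2}\lesssim r^{1/2}$. The function $f^r_p$ is supported in $|y-x|\ge|p-x|$, so $\|f^r_p\|_{L^1}^2\lesssim r/|p-x|$. Use the $L^1$ norm for the modes $k\le r^{-3}$ and the $L^2$ norm for the others. This gives
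\[
|f^r_p|_*^2\lesssim r^{1-6\kappa}/|p-x| .
\]
The average of the second term of \eqref{first2} is thus $O(\delta^{1/2-4\kappa})$.

All these bounds are uniform as the base point moves along a compact horizontal segment.
\end{proof}

\subsection{The continuum equation}

\begin{proof}[Proof of Theorem~\ref{t:main}(c)]
For a site $y$ of the discretised segment, let $l_y$ be the lattice loop with its base point moved to $y$. Let $\cF^\eps(y)$ be its deformation term for the plaquette with lower left corner $y$. A deformation term is unchanged when the base points of the plaquette and of the loop are moved together along a side of the plaquette. So \eqref{lattice}, at the bonds $(y,y+\eps\be_1)$ and $(y,y+\eps\be_2)$ respectively, reads
\begin{align*}
\cF^\eps(y)-\cF^\eps(y-\eps\be_2)&=\eps\,\E I^1_{l_y,\eps}-\sum\pm\,\E W_{l'}W_{l''}&&\text{(vertical segment)},\\
\cF^\eps(y-\eps\be_1)-\cF^\eps(y)&=\eps\,\E I^2_{l_y,\eps}-\sum\pm\,\E W_{l'}W_{l''}&&\text{(horizontal segment)}.
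\end{align*}
These bonds are perpendicular to the segment, so only passages of $l$ itself occur in the sums.

Sum along the segment, with the sign determined by $u$. The left side telescopes and converges to $\cF(l^b)-\cF(l^a)$, by part (a). The Higgs terms converge to the integral in \eqref{MM}, by Lemma~\ref{l:current} and dominated convergence.

Near a transversal crossing, the coordinate of $l$ perpendicular to $u$ is strictly monotone. So for small $\eps$ each crossing produces exactly one passage, which enters with the sign $\operatorname{sgn}(\dot l\cdot u^\perp)$, and there are no other passages. The split loops form convergent diagrams, so their expectations tend to $\la W_{l'}W_{l''}\ra$.
\end{proof}

\section{Some extensions}\label{s:ext}

\subsection{Collections of loops}

The proofs allow arbitrary colour spaces. Theorem~\ref{t:main} therefore remains true when all observables are multiplied by further Wilson loops $W_{l_1}\cdots W_{l_r}$, subject to the same conditions of avoidance and transversality. The lattice equation then also contains mergers, through the identity
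\[
\sum_\alpha\tr(L_\alpha A)\tr(L_\alpha A')=-N^{-2}\tr(AA').
\]
Accordingly, each crossing of the segment by $l_i$, at $z+su$, adds the term
\[
-N^{-2}\operatorname{sgn}(\dot l_i\cdot u^\perp)\Big\la W_{l^sl_i}\prod_{k\ne i}W_{l_k}\Big\ra
\]
to the right side of \eqref{MM}, with $l_i$ based at the crossing.

\subsection{The Higgs field does not decouple}

\begin{proposition}
If $G$ acts non-trivially on $\mfh$, then the pure Yang--Mills formula $\la W_l\ra=e^{-\mathrm{area}(l)/2}$ fails for some rectangle, and $J_2$ is not identically zero.
\end{proposition}

\begin{proof}
Suppose that the formula holds for all rectangles. Let $\psi$ be the vector at height $\frac12$ without strands, so that $\|\psi\|^2=Z$. Let $\zeta$ be the invariant unit vector in $\C^N\otimes\overline{\C^N}$. Let $\psi_r$ be the vector at height $\frac12$ when two strands at $x<y$ are created in the state $\zeta$ at height $\frac12-r$. The formula for the rectangles of heights $r$ and $2r$ gives
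\[
\la\psi\otimes\zeta,\psi_r\ra=Ze^{-r(y-x)/2},\qquad\|\psi_r\|^2=Ze^{-r(y-x)} .
\]
This is equality in the Cauchy--Schwarz inequality, so $\psi_r=e^{-r(y-x)/2}\psi\otimes\zeta$. Differentiate at $r=0$ and use \eqref{move}. The vectors $L_\alpha^{(2)}\zeta$ are linearly independent, so $E^\alpha(p)\psi=0$ for all $\alpha$ and $p$.

Let $f$ and $f'$ be smooth and supported to the left and to the right of $p$ respectively. Taking the expectation in $\psi$ of the commutator of $E^\alpha(p)$ with $\la L_\alpha\phi(f),\phi(f')\ra$, we find that $\la L_\alpha\phi(f),L_\alpha\phi(f')\ra$ has expectation zero. But by \eqref{W2}, the kernel of this two-point function is a bounded function plus $Z\|L_\alpha\|_{\mathrm{HS}(\mfh)}^2$ times the free covariance. The latter diverges on the diagonal, which is a contradiction.

Now suppose that $J_2\equiv0$. Let $l$ be a counterclockwise rectangle based on its right side, and take $u=\be_1$. By \eqref{MM}, $\cF(l^s)$ is constant in $s>0$. By \eqref{F}, it tends to zero at the right wall, so it vanishes. Then \eqref{D} gives $\cD=-\frac12\la W_l\ra$ on the right side of the rectangle. Moving that side and using \eqref{move} and \eqref{diff}, we recover the pure Yang--Mills formula, which we have excluded.
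\end{proof}

\subsection{The large $N$ limit}

Let $\mathsf m(l)$ be the planar master field, that is, the limit as $N\to\infty$ of the Wilson loop expectation in pure continuum Yang--Mills theory on the plane \cite{Lev}.

\begin{theorem}
Let $\mfh=\C^N$ and $P(\phi)=\lambda|\phi|^4/N+\lambda'|\phi|^2$, with $\lambda>0$ and $\lambda'\in\R$ fixed. For loops $l_1,\dots,l_r$ made of axis-parallel segments,
\[
\lim_{N\to\infty}\la W_{l_1}\cdots W_{l_r}\ra=\mathsf m(l_1)\cdots\mathsf m(l_r).
\]
\end{theorem}

\begin{proof}
Let $\E_0$ and $\mathbf P_0$ refer to the pure lattice theory. Let $\rho_\eps(Q)$ be the integral of the Higgs weight over $\phi$, normalised so that $\E_0\rho_\eps=Z_\eps$. Then $\E_0\rho_\eps^2$ is the partition function $Z_\eps$ of the doubled model, with Higgs space $\mfh\oplus\mfh$ and potential $P(\phi_1)+P(\phi_2)$. Indeed, the counterterms and the constants $c_\eps$ add.

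We follow the dependence on $N$ in Lemma~\ref{l:ren} for the doubled model. The constants in Steps 1--4 are at most polynomial in $N$, since they come from sums over colour indices. We have $\sum_\alpha|L_\alpha\phi|^2=|\phi|^2$ and $e_\Lambda\le CN\log^2\Lambda$. Completing the square in the potential, the first bound of \eqref{cutoff} becomes $U^\Lambda\ge-CN\log^2\Lambda$, with $C$ independent of $N$. Taking for $\Lambda$ a large power of $N+m+1$, or $n$ if that is smaller, gives $U\ge-CN\log^2(N+m+1)$ on $\cN\le m$.

In \eqref{IMS}, let the first element of the partition equal $1$ on $\cN\le N^{C'}$. The double commutators are polynomial in $N$ and are supported on $\cN\ge N^{C'}-4$. For large $C'$ they are therefore bounded by $\cN/2$. Hence $U\ge-\cN-CN\log^2N$ for $N\ge2$, and \eqref{evol} gives
\[
\lim_{\eps\to0}\E_0\rho_\eps^2\le e^{CN\log^2N}.
\]

Under $\mathbf P_0$, the holonomy of an axis-parallel loop converges in law, up to conjugation, to a fixed word in independent heat kernel variables on $U(N)$ \cite{Dri,Lev}. The normalised trace of this word is $C/N$-Lipschitz. Since $U(N)$ has non-negative Ricci curvature, its heat kernels satisfy Gaussian concentration with dimension-free constants \cite{BGL}. So for $\eta>0$ and large $N$,
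\[
\limsup_{\eps\to0}\mathbf P_0(|W_l-\mathsf m(l)|\ge\eta)\le Ce^{-cN^2\eta^2}.
\]
By the Cauchy--Schwarz inequality and $Z\ge1$, the same event under \eqref{measure} has limiting probability at most $C\exp(CN\log^2N-cN^2\eta^2/2)$. This tends to zero, and $|W_l|\le1$.
\end{proof}

\end{document}
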